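\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{Fission of a rotating liquid ring. Figures of equilibrium with conical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A figure of equilibrium is a homogeneous liquid body which rotates rigidly under its own gravity. Computations have long indicated that a family of such figures can pass through a contact configuration and break into pieces. We prove that this happens. For every large $N$, a connected family of figures joins an axisymmetric ring to $N$ detached, nearly spherical bodies. Each member is an analytic solid torus, a union of $N$ analytic balls, or a necklace of $N$ balls which touch at $N$ conical points, and all three kinds occur. The cones have half-angle $\arctan\sqrt2$, and the necks of the nearby smooth figures are asymptotic to hyperboloids.
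\end{abstract}
\maketitle

\section{Introduction.}

We are interested in the shapes of a homogeneous incompressible liquid which rotates as a rigid body under its own gravity. Take the units in which the density is one and $4\pi G=1$. Let $(\rho,\theta,z)$ be the cylindrical coordinates in $\R^3$ and put
\[
\Phi_\sigma(X)=\int\Gamma(X-Y)\sigma(Y)\,dY,\qquad \Gamma(X)=\frac1{4\pi|X|},\qquad \Phi_D=\Phi_{\chi_D}.
\]
A bounded open set $D$ is a \emph{figure of equilibrium} if, for some constant $\omega>0$,
\begin{equation}\label{fig}
p=\Phi_D+\frac\omega2\rho^2-{\rm const}\quad\text{is positive in $D$ and vanishes on $\partial D$.}
\end{equation}
The rotation of $D$ with angular velocity $\sqrt\omega$ and pressure $p$ then solves the free boundary Euler--Poisson system.

The smooth theory is classical. It contains the ellipsoids of Maclaurin and Jacobi \cite{chandra}, the figures which bifurcate from them, thin rings \cite{poincare,dyson}, and systems of distant bodies \cite{darwin}; see \cite{licht} for existence proofs. Apart from the ellipsoids these figures are built by perturbation, and along each family the boundary stays smooth and the topology does not change. Variational methods and global continuation give large solutions of related models, where the rotation is not uniform or the fluid is compressible \cite{auch,cf,mccann,sw}.

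Two questions have accompanied the subject since Poincar\'e and Darwin. The first is whether a figure can have singular boundary points. Contact configurations are classical in the Roche model, where dense cores carry a light envelope. A homogeneous liquid, however, creates the whole field itself. The possible singularities have been studied in \cite{cf,cw}, and, for the underlying unstable obstacle equation, in \cite{mw,asw,minne}. These works do not produce a singular figure.

The second question is that of \emph{fission}: can a connected figure be deformed into a disconnected one through figures of equilibrium? The numerical evidence says yes. Dumbbells pinch into binaries \cite{ehs}, and flat spheroids shed rings \cite{akm}. Eriguchi and Hachisu \cite{eh} computed systems of $N=3,4,5$ equal bodies and observed that for $N\ge4$ they seem to merge into a ring as they approach each other. As far as we know, neither question has had a rigorous answer for a homogeneous liquid. We answer both by proving the scenario of \cite{eh} for all large $N$.

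The main obstacle is the moment of contact, when the second derivatives of $p$ become unbounded. We treat it with an idea of Denisov \cite{den}, who desingularized a right-angle crossing in a cut-off model for two rotating vortex patches. Near the crossing, the self-induced field is dominated by a logarithmically large \emph{local} term. After division by the logarithm, the nonlocal part is a small error, uniformly in the width of the neck, and the boundary is a hyperbola. We show that the same mechanism works for the full problem \eqref{fig} and gives a hyperboloid. To track the dominant term we use the scale-by-scale projection onto quadratic polynomials of Andersson, Shahgholian and Weiss \cite{asw}, who also identified the limiting cone at a fixed singular point. For recent results on singular and global families of steady vortices, see \cite{htz,qz}.

Section 2 states the results and Section 3 collects preliminary facts. Section 4 sets up a continuation argument and reduces the problem to three claims. They are verified in Sections 5, 6, and 7, and Section 8 finishes the proofs. Two computations are postponed to the Appendix.

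\smallskip
{\it Notation.} The letters $c,C$ stand for positive constants which do not depend on $N$ and may change from line to line. We write $F_1\sim F_2$ if $cF_1\le F_2\le CF_1$. A \emph{continuum} is a compact connected metric space. $I_0$ and $K_0$ are the modified Bessel functions, and $k_*\approx1.0668$ is the only root of $I_0(k)K_0(k)=1/2$.

\section{The figures with $N$-fold symmetry and the main result.}

We measure the distance between two figures by the volume of their symmetric difference. The two questions can then be stated as follows.

\medskip
{\bf Problem 1.} {\it Is there a figure of equilibrium whose boundary has a singular point?}

\medskip
{\bf Problem 2.} {\it Is there a connected family of figures of equilibrium which contains both a connected figure and a disconnected one?}

\medskip
We consider the figures which are invariant under the rotation by $2\pi/N$ and the reflections $\theta\to-\theta$, $z\to-z$. Dilations preserve \eqref{fig}, and we fix the scale by
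\begin{equation}\label{norm}
\int_D\rho^2\,dX=R^2|D|,\qquad R=N/\pi.
\end{equation}
Such a figure is called
\begin{itemize}
\item \emph{detached}, if $\overline D$ consists of $N$ disjoint topological balls with real analytic boundaries;
\item a \emph{necklace}, if $\overline D$ consists of $N$ topological balls, each ball meets each of its two neighbors at one point, there are no other intersections, and $\partial D$ is real analytic away from these $N$ points;
\item a \emph{ring}, if $\overline D$ is a solid torus with real analytic boundary.
\end{itemize}

\begin{theorem}\label{main}
There is $N_0$ such that for every $N\ge N_0$ there exists a connected family $\mathcal C_N$ of figures of equilibrium, with the above symmetries and normalization, which has the following properties.
\begin{enumerate}
\item Every member is detached, a necklace, or a ring.
\item $\mathcal C_N$ contains detached figures of arbitrarily small volume. As the volume tends to zero, their rescaled components converge to round balls.
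\item $\mathcal C_N$ contains an axisymmetric ring. As $N\to\infty$, its meridian section converges to a disc of radius $k_*/\pi$.
\item $\mathcal C_N$ contains a necklace.
\end{enumerate}
\end{theorem}

The next theorem describes the passage through contact. Given a point $X_*$ of the half-plane $\theta=\pi/N$, let $X=(\xi,\eta_1,\eta_2)$ be the Cartesian coordinates centered at $X_*$ in the azimuthal, radial, and vertical directions. For small $|\mu|$, let $\lambda\ge0$ be the small root of
\[
\lambda^2\log(1/\lambda)=6\sqrt3\,|\mu|.
\]

\begin{theorem}\label{neck}
There are $\mu_0,r_0>0$, independent of $N\ge N_0$, with the following property. For every $\mu\in(-\mu_0,\mu_0)$, the family $\mathcal C_N$ contains a figure for which $p$ has a critical point $X_*$ in the half-plane $\theta=\pi/N$ with $p(X_*)=\mu$. This figure is detached if $\mu<0$, a necklace if $\mu=0$, and a ring if $\mu>0$. For $|X|<r_0$ and $d=\max(|X|,\lambda)$,
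\begin{equation}\label{expansion}
\begin{aligned}
p&=\mu+\frac{\log(1/d)}{6\sqrt3}\,(2\xi^2-|\eta|^2)+O\bigl(|X|^2\log^{7/8}(1/d)\bigr),\\
\nabla p&=\frac{\log(1/d)}{6\sqrt3}\,\nabla(2\xi^2-|\eta|^2)+O\bigl(|X|\log^{7/8}(1/d)\bigr),
\end{aligned}
\end{equation}
uniformly in $\mu$ and $N$. Every necklace in $\mathcal C_N$ satisfies \eqref{expansion} with $\mu=0$ at its contact points.
\end{theorem}

{\bf Remark.} By \eqref{expansion}, a necklace has the tangent cone $|\eta|^2=2\xi^2$ at each contact point. As $\mu\to\pm0$, the surface $\partial D$ magnified by $1/\lambda$ converges in $C^1_{loc}$ to the hyperboloid $|\eta|^2-2\xi^2=\pm1$. This is the three-dimensional counterpart of the hyperbola in \cite{den}.

{\bf Remark.} The number $k_*$ is the threshold of gravitational instability of a liquid cylinder, found by Chandrasekhar and Fermi \cite{chf}.

{\bf Remark.} The number $N_0$ comes from compactness and is not explicit. The case $N=2$, which is Darwin's problem of two equal bodies, remains open. We do not prove that $\mathcal C_N$ is a curve, and we make no claim about dynamical stability.

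\section{Preliminaries.}

\subsection{Monotone densities}
We use the coordinates
\[
x=R\theta,\qquad y=(y_1,y_2)=(\rho-R,z),\qquad dX=(1+y_1/R)\,dx\,dy,
\]
and the function
\[
q=\frac{\rho^2-R^2}{2R}=y_1+\frac{y_1^2}{2R}.
\]
The $N$-fold symmetry is $2$-periodicity in $x$, and \eqref{norm} says that $\int_Dq\,dX=0$. For a periodic set $S$, we put $S_0=S\cap\{|x|<1\}$ and call it the \emph{cell} of $S$.

Let $\T=\{|y|<H\}$, where $H>1$ is an absolute constant chosen in Section 5 and $R>2H$. Denote by $\K$ the set of measurable functions $0\le\sigma\le1$ which vanish outside $\T$ and are
\begin{itemize}
\item even and $2$-periodic in $x$, and nonincreasing for $0<x<1$;
\item even in $y_2$, and nonincreasing for $y_2>0$.
\end{itemize}
It is convex and compact in the weak-$*$ topology, which on $\K$ is the topology of $H^{-1}(\R^3)$. Let $m(\sigma)$ be the integral of $\sigma$ over one cell.

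\begin{lemma}\label{mono}
If $\sigma\in\K$ and $\sigma\ne0$, then $\partial_z\Phi_\sigma<0$ for $z>0$. Moreover, $\partial_x\Phi_\sigma<0$ for $0<x<1$, unless $\sigma$ and $\Phi_\sigma$ are independent of $x$.
\end{lemma}
\begin{proof}
On each vertical line, $\sigma$ is a superposition of indicators of symmetric intervals. The vertical field of such an interval points to the plane $z=0$, which gives the first claim. The function $-\partial_\theta\Phi_\sigma$ is continuous and superharmonic in the wedge $0<\theta<\pi/N$, and it vanishes on the boundary of the wedge and at infinity. The second claim follows from the strong maximum principle.
\end{proof}

\subsection{The straight geometry}
For $N=\infty$, we regard $(x,y)$ as Cartesian coordinates and set $q=y_1$. The set $\K$ is defined as before, and
\[
\Phi_\sigma(X)=\int_{\R^3}\bigl(\Gamma(X-Y)-\Gamma(Y)\bigr)\sigma(Y)\,dY.
\]
This integral converges absolutely. The first claim of Lemma \ref{mono} holds with the same proof.

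\begin{lemma}\label{limit}
Let $N_k\to\infty$ and let the corresponding $\sigma_k\in\K$ converge weak-$*$ to $\sigma$ as functions of $(x,y)$. Then $\Phi_{\sigma_k}-\Phi_{\sigma_k}|_{x=0,\,y=0}$ converges in $C^1_{loc}$ to the straight potential $\Phi_\sigma$.
\end{lemma}
\begin{proof}
The part of $\T$ at distance greater than $L$ from a point contributes $O(1/L)$ to the gradient at that point, uniformly in $N$. On bounded sets the coordinates tend smoothly to the Cartesian ones, and $\nabla\Gamma$ is locally integrable.
\end{proof}

\subsection{Three known results}
We will use the following facts.

\smallskip
{\it Continuation} \cite{browder}. Let $\K$ be a compact convex subset of a Banach space, $J$ a compact interval, and $T:J\times\K\to\K$ a continuous map. Then $\{(s,\sigma):T(s,\sigma)=\sigma\}$ contains a continuum whose projection covers $J$.

{\it Boundary bumping} \cite[Chapter V]{nadler}. If $U$ is a proper open subset of a continuum, then the closure of each component of $U$ meets the complement of $U$.

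{\it Analyticity} \cite{kns,cgk}. If $-\Delta p=\chi_{\{p>0\}}-2\omega$ near a point where $p=0$ and $\nabla p\ne0$, then $\{p=0\}$ is a real analytic surface near that point.

\section{The continuation scheme.}

We work with densities and not with parameterized surfaces, so that a change of topology does not interrupt the argument. The map below is a version of the self-consistent field iteration \cite{hachisu}. The liquid is placed in a container, and we show afterwards that it does not touch the walls.

The constants $\kappa\ge2$, $m_1>1$, and $H\ge\sqrt{m_1}$ are fixed in Section 5. After that we choose a small $m_0$ with $\kappa m_0^{1/3}\le1/2$, and finally a large $N_0$. Let
\[
B(m)=\bigcup_j\bigl\{(x-2j)^2+|y|^2<\kappa^2m^{2/3}\bigr\},
\]
and write $B(m_0)=\{|y|<g(x)\}$. The volume $m$ per cell and the container $Q$ depend on a parameter $s\in(0,3]$:
\[
\begin{array}{lll}
0<s\le1: & m=sm_0, & Q=B(m);\\[2pt]
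1\le s\le2: & m=m_0, & Q=\{|y|<(2-s)g(x)+(s-1)H\};\\[2pt]
2\le s\le3: & m=m_0+(s-2)(m_1-m_0), & Q=\T.
\end{array}
\]
In all cases $\chi_Q\in\K$ and $c\le m/|Q_0|\le1/2$. For $\sigma\in\K$, put
\[
\Psi=\Phi_\sigma-|m(\sigma)-m|\,z^2.
\]
The last term vanishes at the fixed points considered below. It ensures that $\partial_z\Psi<0$ for $z>0$ even if $\sigma=0$.

\begin{lemma}\label{map}
Let $N$ be large. For $s\in(0,3]$ and $\sigma\in\K$, there is a unique pair $(\beta,E)$ for which the set $D=Q\cap\{\Psi+\beta q>E\}$ satisfies
\begin{equation}\label{constraints}
|D_0|=m,\qquad\int_{D_0}q\,dX=0.
\end{equation}
This pair depends continuously on $(s,\sigma)$, and
\begin{equation}\label{mult}
m^{1/3}|\beta|+\bigl|E-\Psi|_{x=0,\,y=0}\bigr|\le C\osc_Q\Psi.
\end{equation}
For $s\le1$, neither $C$ nor the lower bound on $N$ depends on $m_0$. The map $T(s,\sigma)=\chi_D$, with $T(0,\sigma)=0$, takes $[0,3]\times\K$ to $\K$ and is continuous into $L^1$.
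\end{lemma}
\begin{proof}
Subtracting a constant, assume that $\Psi=0$ at $x=0$, $y=0$. The level sets of $\Psi+\beta q$ have measure zero, by the strict monotonicity in $z$. Hence the convex function
\[
\Lambda(\beta,E)=\int_{Q_0}(\Psi+\beta q-E)_+\,dX+Em
\]
is $C^1$, and \eqref{constraints} means that $\nabla\Lambda=0$. Let $l=\beta y_1-E$ and $\vartheta=m/|Q_0|$. Since $Q$ is symmetric in $y_1$,
\[
\int_{Q_0}l_+\,dxdy+Em=\int_{Q_0}(l_+-\vartheta l)\,dxdy\ge\vartheta\int_{Q_0}|l|\,dxdy,
\]
and $\int_{Q_0}|l|\,dxdy$ is at least each of the numbers $|E||Q_0|$ and $|\beta|\int_{Q_0}|y_1|\,dxdy$. Replacing $y_1$ by $q$ and $dxdy$ by $dX$ therefore produces an error $O(1/N)\int_{Q_0}|l|\,dxdy$. For large $N$ we get
\[
\Lambda(\beta,E)-\Lambda(0,0)\ge cm\,(m^{1/3}|\beta|+|E|)-2|Q_0|\osc_Q\Psi.
\]
So a minimizer exists and satisfies \eqref{mult}.

Let $p$ and $\tilde p$ be the functions $\Psi+\beta q-E$ for two minimizers. Then $\Lambda$ is constant on the segment between them, which forces $p\tilde p\ge0$ in $Q$. The function $p$ takes both signs in the connected set $Q_0\cap\{z>0\}$, so it has a zero there. Near that zero, $\{p=0\}$ is a graph over $(\rho,\theta)$ across which $p$ changes sign. Thus $\tilde p=0$ on this graph. Since $p-\tilde p$ is an affine function of $q$, it vanishes identically.

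Lemma \ref{mono} gives $\chi_D\in\K$. If $(s_k,\sigma_k)\to(s,\sigma)$ with $s>0$, then $\Psi_k\to\Psi$ uniformly. The minimizers converge by \eqref{mult} and uniqueness, and the sets converge in measure because the level sets are null. Continuity at $s=0$ holds since $m\to0$.
\end{proof}

A fixed point of $T(s,\cdot)$ with $s>0$ is a set $D$ which satisfies \eqref{constraints} and
\begin{equation}\label{fixed}
D=Q\cap\{p>0\},\qquad p=\Phi_D+\beta q-E.
\end{equation}
Here $p$ has the form \eqref{fig} with $\omega=\beta/R$. If $p<0$ on $\partial Q$ and $\beta>0$, then $D$ is a figure of equilibrium. We will prove the following for small $m_0$ and large $N$.

\begin{enumerate}
\item[(a)] Small bodies. For $0<s\le1$, every fixed point is detached and has $p<0$ on $\partial Q$. For $s=1$, it has $p\le-c$ on $\overline\T\setminus B(m_0)$.
\item[(b)] The ends of the last stage. For $s=2$, every fixed point is axisymmetric or lies in $B(m_0)$. For $s=3$, every fixed point is axisymmetric.
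\item[(c)] The shape. For $2\le s\le3$, every fixed point has $p<0$ on $\partial\T$ and is detached, a necklace, or a ring.
\end{enumerate}

\section{The straight chain.}

In this section $N=\infty$ and $r=|y|$. A \emph{straight solution} in $Q$ is a set with $\chi_D\in\K$ such that
\[
D=Q\cap\{u>0\},\qquad u=\Phi_D+\beta y_1-E,\qquad 0<m=|D_0|<|Q_0|,\qquad\int_{D_0}y_1=0.
\]

\subsection{Symmetry}

\begin{lemma}\label{sym}
For a straight solution in $\T$ or in $B(m)$, we have $\beta=0$, $u=u(r,x)$, and $u_r<0$ for $r>0$. The analogous statement holds when $Q$ is a single ball centered at the origin, $\Phi_D$ is the ordinary potential, and $D$ has its barycenter at the origin. In that case $\beta=0$ and $D$ is a concentric ball.
\end{lemma}
\begin{proof}
We use moving planes in integral form (cf.\ \cite{fraenkel}). Let $e=(e_1,e_2)$ be a unit vector in the $y$-plane with $\beta e_1\ge0$. For $\nu\le0$, let $\Pi_\nu=\{y\cdot e<\nu\}$, and let $X^\nu$ be the reflection of $X$ in $\partial\Pi_\nu$. For $X\in\Pi_\nu$,
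\begin{equation}\label{reflect}
u(X^\nu)-u(X)=2\beta e_1(\nu-y\cdot e)+\int_{\Pi_\nu}\bigl(\Gamma(X-Y)-\Gamma(X^\nu-Y)\bigr)\bigl(\chi_D(Y^\nu)-\chi_D(Y)\bigr)dY.
\end{equation}
Call $\nu$ good if $\chi_D(Y^\nu)\ge\chi_D(Y)$ a.e.\ in $\Pi_\nu$. The good values form a closed set which contains $(-\infty,-H]$.

Let $\nu<0$ be good. Equality cannot hold a.e., since $\int_{D_0}y=0$. By \eqref{reflect}, $u(X^\nu)>u(X)$ in $\Pi_\nu$ and $\partial_eu>0$ on $\partial\Pi_\nu$. As $u$ is $C^1$ and periodic, we have $u(X^{\nu'})>u(X)$ in $Q\cap\Pi_{\nu'}$ for all $\nu'<0$ close to $\nu$. The reflection maps $Q\cap\Pi_{\nu'}$ into $Q$, so $\nu'$ is good. Hence all $\nu\le0$ are good.

For $\nu=0$, the condition $\int_{D_0}y=0$ forces equality. One of the vectors $\pm e$ is always admissible, so $D$ is symmetric in every plane through the $x$-axis. Thus $D$ (up to a null set) and $\Phi_D$ are invariant under rotations about that axis. As in Lemma \ref{map}, $u$ has a zero in $Q$ with $y_2>0$. If $\beta\ne0$, then $u$ changes sign on the circle through this zero, which contradicts the invariance. So $\beta=0$, and $\partial_eu>0$ in $\Pi_0$ means that $u_r<0$. For a single ball, the same proof applies with all directions $e$ in $\R^3$.
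\end{proof}

\subsection{Bounds on the profile}
By Lemma \ref{sym}, a straight solution in $\T$ has the form $D=\{r<f(x)\}$. The profile $f\le H$ is continuous, even, periodic, and nonincreasing on $[0,1]$. If $f$ is constant, we call $D$ a \emph{cylinder}. The radial attraction of a disc of radius $f$ at axial distance $x$ equals
\[
\frac f{4\pi}\int_0^{2\pi}\frac{\cos\phi\,d\phi}{(r^2+f^2-2rf\cos\phi+x^2)^{1/2}}
=\frac{rf^2}{4\pi}\int_0^{2\pi}\frac{\sin^2\phi\,d\phi}{(r^2+f^2-2rf\cos\phi+x^2)^{3/2}}.
\]
Therefore
\begin{equation}\label{ur}
-u_r(r,x)\ge\frac r4\int_\R\frac{f(x')^2\,dx'}{\bigl((r+f(x'))^2+(x-x')^2\bigr)^{3/2}}.
\end{equation}

Suppose now that $D$ is not a cylinder, so that $b=f(1)<a=f(0)$. In the slab $0<x<1$, the function $-u_x$ is bounded, superharmonic and not harmonic, and it vanishes on the faces. Hence it is positive. For $b<r<a$, define $h(r)\in(0,1)$ by $u(r,h(r))=0$. The function $h$ is decreasing, and $u(a,0)\ge0\ge u(b,1)$. If $G$ is the Dirichlet Green function of the slab, then
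\begin{equation}\label{ux}
-u_x(X)=\int_{b<|y'|<a}G\bigl(X,(h(|y'|),y')\bigr)\,dy'.
\end{equation}
Comparison with the half-space $x>0$ gives, for $X=(x,y)$ and $Y=(x',y')$,
\begin{equation}\label{green}
0<G(X,Y)\le\min\bigl(|X-Y|^{-1},\ xx'|X-Y|^{-3}\bigr).
\end{equation}

\begin{lemma}\label{bounds}
There are constants $A$ and $\kappa\ge2$, independent of $H>1$, such that every straight solution in $\T$ other than a cylinder satisfies $f\le A$. If moreover $\kappa m^{1/3}\le1/2$, then $\overline D\subset B(m)$.
\end{lemma}
\begin{proof}
All constants in this proof are independent of $H$.

(1). Suppose $b\ge a/4$. By \eqref{ur}, $-u_r(r,0)\ge ca$ for $b<r<a$. Hence
\[
ca(a-b)\le u(b,0)-u(a,0)\le u(b,0)-u(b,1)=-\int_0^1u_x(b,x)\,dx.
\]
By \eqref{green}, $\int_0^1G\,dx\le k(|y-y'|)$, where $k(t)=C\log(e/t)$ for $t\le1$ and $k(t)=Ct^{-3}$ for $t\ge1$. A disc of radius $t$ meets any circle in a set of length at most $2\pi t$. So the integral of $k(|y-y'|)$ over any circle is bounded by a constant. By \eqref{ux}, the right-hand side above is at most $C(a-b)$. Thus $a\le C$.

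(2). Suppose $b<a/4$ and put $h_0=h(a/4)$. We claim that $a\le Ch_0$, and we may assume that $h_0\le a$. Since $f\ge a/4$ on $[-h_0,h_0]$, the bound \eqref{ur} gives $-u_r(r,0)\ge ch_0$ for $a/2<r<a$. Hence
\[
cah_0\le u(a/2,0)=-\int_0^{h(a/2)}u_x(a/2,x)\,dx.
\]
We estimate the integrand by \eqref{ux} and \eqref{green}, using $x\le h_0$. In the region $|y'|\ge a/4$ we have $x'\le h_0$, so this region contributes at most
\[
\int_{\R^2}\min\bigl(|y-y'|^{-1},h_0^2|y-y'|^{-3}\bigr)dy'\le Ch_0.
\]
In the region $|y'|<a/4$ we have $|X-Y|\ge c(a+x')$, so $G\le Ch_0/a^2$ and the contribution is again at most $Ch_0$. Thus $cah_0\le Ch_0^2$, as claimed. Since $h_0\le1$ and $m\ge ca^2h_0$, we obtain
\begin{equation}\label{pancake}
a\le C\min(1,m^{1/3}).
\end{equation}
Together with (1), this proves the first statement.

(3). Let $\ell=\kappa_1m^{1/3}\le1/4$, where $\kappa_1$ is a large constant. We show that $f(2\ell)=0$. Otherwise, put $f_1=f(\ell)$ and $f_2=f(2\ell)>0$. From $2\pi\ell f_1^2\le m$ we get $f_1\le\kappa_1^{-3/2}\ell<H$. Therefore $u(f_1,\ell)=u(f_2,2\ell)=0$, which gives $f_2<f_1$ and
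\begin{equation}\label{balance}
-\int_\ell^{2\ell}u_x(f_1,x)\,dx=-\int_{f_2}^{f_1}u_r(r,2\ell)\,dr.
\end{equation}

For $f_2<|y'|<f_1$, the source in \eqref{ux} has $x'\in(\ell,2\ell)$. It is at distance at least $\ell$ from the faces of the slab, so $G\ge\Gamma-1/(4\pi\ell)$. Also, $|X-Y|\le2f_1+|x-x'|$. Hence the left-hand side of \eqref{balance} is at least
\[
\frac14(f_1^2-f_2^2)\Bigl(\log\frac\ell{2f_1}-1\Bigr).
\]

For the right-hand side, split $D$ into two parts. The part in $\{r<f_1\}$ creates a field of size at most $Cf_1$. The rest lies at distance at least $\ell$ from the plane $x=2\ell$. On that plane its potential is radial and has Hessian at most $Cm/\ell^3\le C$, so its radial derivative is at most $Cr$. Thus the right-hand side of \eqref{balance} is at most $Cf_1(f_1-f_2)\le C(f_1^2-f_2^2)$. This is a contradiction for large $\kappa_1$.

So $f(2\ell)=0$. In particular $b=0$, and \eqref{pancake} applies. The second statement follows with a large $\kappa\ge4\kappa_1$.
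\end{proof}

We now fix $m_1>\max(2\pi A^2,1)$ and $H=A+\sqrt{m_1}$. Every straight solution in $\T$ with $m\le m_1$ then has $f<H$, so $u<0$ on $\partial\T$. For $m=m_1$, it is a cylinder. The cylinder of radius $k_*/\pi$ has cell volume $m_*=2k_*^2/\pi<1<m_1$, and we will take $m_0<m_*$.

\section{The fixed points for large $N$.}

The following compactness property will be used several times. Take fixed points $D^k$ with $N_k\to\infty$ and with either $s_k=1$ or $s_k\in[2,3]$. By \eqref{mult}, $\beta_k$ and $p_k$ are bounded on $\overline\T$. By Lemma \ref{limit}, along a subsequence
\begin{equation}\label{compact}
p_k\to u\quad\text{in }C^1(\overline\T).
\end{equation}
The level sets of $u$ are null, by the strict monotonicity in $y_2$. So $D^k$ converges in measure on a cell, and the limit is a straight solution with pressure $u$.

\subsection{The proof of (a)}

\begin{lemma}\label{small}
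Consider the fixed points with $s\le1$. As $m\to0$, the function $m^{-2/3}p(m^{1/3}x,m^{1/3}y)$ converges in $C^1_{loc}$ to $\Phi_{B}-{\rm const}$, where $B$ is the ball of unit volume centered at the origin and the limit vanishes on $\partial B$. The convergence is uniform in large $N$.
\end{lemma}
\begin{proof}
Take any sequence with $m\to0$. After the dilation, the coordinates tend to the Cartesian ones and $m^{-1/3}q$ tends to $y_1$. The other $N-1$ bodies create a field of size at most $C\sum_jm/j^2$, which becomes $O(m^{2/3})$ after rescaling. Thus $\osc_Q\Phi_D\le Cm^{2/3}$, and the rescaled multipliers are bounded by \eqref{mult}. Any limit solves the problem in the single ball of radius $\kappa$, with unit volume and with barycenter at the origin. Lemma \ref{sym} identifies it.
\end{proof}

Fix $m_0$ so small that, for $s\le1$, we have $p\le-cm^{2/3}$ on $\partial Q$ and the cell $D_0$ is a $C^1$-small perturbation of a ball, with $\nabla p\ne0$ on its boundary. This gives the first part of (a).

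Let $s=1$, and let $u$ be a limit as in \eqref{compact}. It satisfies $u\le-c$ on $\partial B(m_0)$. By Lemma \ref{sym}, $u$ is nonincreasing along the rays from the origin within the cell. Hence $u\le-c$ on $\overline\T\setminus B(m_0)$, and the second part of (a) follows for large $N$.

\subsection{The proof of (b)}

\begin{lemma}\label{rigid}
Suppose that the fixed points in \eqref{compact} have $s_k\in[2,3]$, are not axisymmetric, and converge to a cylinder of radius $a$. Then $a=k_*/\pi$.
\end{lemma}
\begin{proof}
On the boundary $S$ of the cylinder we have $|\nabla u|=a/2$. So the surfaces $S_k=\partial D^k$ converge to $S$ in $C^1$. Put $\psi_k=-\partial_xp_k$. Since rotations commute with the convolution by $\Gamma$,
\[
\psi_k(X)=\int_{S_k}\Gamma(X-Y)\frac{\psi_k(Y)}{|\nabla p_k(Y)|}\,dS(Y).
\]
By Lemma \ref{mono}, $\psi_k>0$ for $0<x<1$. Multiply $\psi_k$ by a constant so that $\max_{S_k}|\psi_k|=1$. The density in this integral is then bounded. It is odd in $x$, so it has zero mean over each cell, and a cell at distance $j$ contributes $O(j^{-2})$. The potentials of bounded densities on uniformly $C^1$ surfaces are equicontinuous. Hence a subsequence of $\psi_k$ converges uniformly on $\overline\T$ to an odd periodic function $\psi$ with
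\[
\max_S|\psi|=1,\qquad\psi\ge0\ \text{ for }0<x<1,\qquad\psi(X)=\frac2a\int_S\Gamma(X-Y)\psi(Y)\,dS(Y),
\]
where the integral is summed cell by cell. On $S$, the potential of the density $\sin\pi x$ equals $aI_0(\pi a)K_0(\pi a)\sin\pi x$. Multiply the equation by $\sin\pi x$ and integrate over one cell of $S$. Since $\int\psi\sin\pi x\,dS>0$, we get $2I_0(\pi a)K_0(\pi a)=1$.
\end{proof}

Take a sequence of fixed points which are not axisymmetric, with $N_k\to\infty$ and with $s=2$ or $s=3$. Since $m_0<m_*<m_1$, Lemma \ref{rigid} shows that no limit is a cylinder. For $s=3$, this contradicts the choice of $m_1$. For $s=2$, Lemma \ref{bounds} and the strict monotonicity of $u$ give $u<0$ on $\overline\T\setminus B(m_0)$. So $D^k\subset B(m_0)$ for large $k$, and (b) follows.

\section{The neck.}

The convergence \eqref{compact} says nothing about $\partial D^k$ near a point where $u=0$ and $\nabla u=0$. There we use the logarithmic growth of the local strain, following the idea of \cite{den}.

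\subsection{A local estimate, uniform in the width of the neck}
Let $X=(\xi,\eta_1,\eta_2)$. We consider functions $v$ on the ball $|X|<1/2$ which are even in $\xi$ and in $\eta_2$ and satisfy
\begin{equation}\label{local}
-\Delta v=\chi_{\{v>0\}}-2\omega,\qquad|\omega|\le1/2,\qquad|v|\le C_0,\qquad\nabla v(0)=0.
\end{equation}
Put $\mu=v(0)$. Fix a smooth radial function $\varphi\ge0$, supported in the unit ball, with integral one. The averaged Hessian
\[
M(t)=\int(D^2v)(e^{-t}X)\,\varphi(X)\,dX,\qquad t\ge3,
\]
is diagonal by the two symmetries, and its trace is bounded. We write its trace-free part as
\[
\tau\diag(2,\,-1-\delta,\,-1+\delta),
\]
where $\delta$ is defined whenever $\tau\ne0$. Let $\gamma=1/(3\sqrt3)$.

\begin{lemma}\label{ode}
There are $\tau_0,\delta_0>0$, depending only on $C_0$, with the following property. Suppose that
\[
\tau(t_0)\ge\tau_0,\qquad|\delta(t_0)|\le\delta_0,\qquad|\mu|\le e^{-2t_0}
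\]
for some $t_0\ge3$. Then, for $|X|\le e^{-t_0}$,
\begin{equation}\label{saddle}
\xi\,\partial_\xi v-\eta\cdot\nabla_\eta v\ge|X|^2,
\end{equation}
and $v$ satisfies \eqref{expansion} with constants which depend only on $C_0$ and $t_0$.
\end{lemma}
\begin{proof}
Let $P_\delta=2\xi^2-(1+\delta)\eta_1^2-(1-\delta)\eta_2^2$. By Lemma \ref{taylor} in the Appendix,
\[
e^{2t}v(e^{-t}X)=\mu e^{2t}+\frac\tau2P_\delta(X)+O(1),\qquad|X|\le1.
\]
Suppose that $\tau\ge1$ and $|\delta|\le1/2$, and put $\varepsilon=(1+|\mu|e^{2t})/\tau$. The left-hand side has the sign of $P_\delta$ outside the set $\{|P_\delta|\le C\varepsilon\}$. By \eqref{flow} and Lemma \ref{cone},
\[
\dot\tau=\gamma+O(\delta^2+\varepsilon),\qquad\frac d{dt}(\tau\delta)=\frac\gamma2\,\delta+O(\delta^2+\varepsilon),
\]
and consequently
\[
\tau\dot\delta=-\frac\gamma2\,\delta+O(\delta^2+\varepsilon).
\]
Choose $\delta_0$ small, then $\varepsilon_0$ much smaller than $\delta_0$, and define $L$ by $\varepsilon_0e^{2L}=10$. Finally, take $\tau_0$ much larger than $L$ and $1/\varepsilon_0$. Let $t_1\in(t_0,\infty]$ be the first time at which $|\mu|e^{2t}=\varepsilon_0\tau$. There are two regimes.

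(1). Scales above the neck: $t_0\le t\le t_1$. Here $\varepsilon\le2\varepsilon_0$ as long as $\tau\ge\tau_0$. The equations show that $\tau$ increases and that $|\delta|$ decreases whenever $|\delta|=\delta_0$. So on the whole interval
\[
|\delta|\le\delta_0,\qquad\frac\gamma2\le\dot\tau\le2\gamma,\qquad\tau\frac{d|\delta|}{dt}\le-\frac\gamma4|\delta|+C\varepsilon.
\]
If $\mu\neq0$, the logarithmic derivative of $|\mu|e^{2t}/\tau$ is at least $1$. Hence $t_1$ is finite exactly when $\mu\ne0$, and $\varepsilon\le1/\tau+\varepsilon_0e^{t-t_1}$. We have
\[
\frac d{dt}\bigl(\tau^{1/8}|\delta|\bigr)\le C\tau^{-7/8}\varepsilon,
\]
and the integral of the right-hand side is bounded. Also, $\tau(t_0)\le Ct_0$ by Lemma \ref{taylor}. Thus $|\delta|\le Ct^{-1/8}$, where constants may now depend on $t_0$. Integrating the equation for $\tau$, we obtain
\begin{equation}\label{growth}
M(t)=\gamma t\diag(2,-1,-1)+O(t^{7/8}),\qquad t_0\le t\le t_1.
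\end{equation}

(2). Scales below the neck: $t\ge t_1$. The constants in this step depend only on $C_0$. Since $|\dot M|\le C$, we have $M(t)=M(t_1)+O(L)$ for $t\le t_2=t_1+L$. On the ball $|X|\le e^{-t_2}$,
\[
e^{2t_2}|v-\mu|\le\tau(t_1)+C(L+1)<10\,\tau(t_1)=e^{2t_2}|\mu|.
\]
So $v$ has no zeros in this ball, and $\Delta v$ is constant there. By \eqref{flow}, $M$ is constant for $t\ge t_2$. Thus
\begin{equation}\label{frozen}
M(t)=M(t_1)+O(L),\qquad t\ge t_1.
\end{equation}

Now apply Lemma \ref{taylor} with $e^{-t}=|X|$. In both regimes $M(t)$ is within $C(L+1)$ of a matrix $\tau\diag(2,-1-\delta,-1+\delta)$ with $\tau\ge\tau_0$ and $|\delta|\le\delta_0$. This gives \eqref{saddle}. If $\mu\ne0$, then $|\mu|\sim t_1e^{-2t_1}$, and so $e^{-t_1}\sim\lambda$. Therefore \eqref{growth} and \eqref{frozen} give \eqref{expansion}.
\end{proof}

The hypothesis of this lemma concerns a single scale, so we can inherit it from the straight chain.

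\begin{lemma}\label{start}
Let a straight solution in $\T$ satisfy $u=0$ at the point $x=1$, $y=0$. Take this point as the origin and let $v=u$. Then $\delta=0$ and $\limsup_{t\to\infty}\tau(t)=+\infty$.
\end{lemma}
\begin{proof}
The rotational symmetry gives $\delta=0$. Since $u_r\le0$, Lemma \ref{taylor} shows that $\tau$ is bounded below. Suppose that it is also bounded above. Then $|\nabla v|\le C|X|$, by the same lemma.

The solution is not a cylinder, since the pressure of a cylinder is positive on its axis. Hopf's lemma for $-u_x$ then gives $v\ge c\xi^2$ on the axis near the origin. Also, $-u_r\ge cr$ by \eqref{ur}. Hence, near the origin,
\[
c\xi^2-Cr(r+|\xi|)\le v\le C\xi^2-cr^2.
\]
So $f(1+\xi)\sim|\xi|$ for small $\xi$. Now \eqref{ur} gives $-u_r(r,1)\ge cr\log(1/r)$ for small $r$, which contradicts $|\nabla v|\le C|X|$.
\end{proof}

\subsection{The proof of (c)}
For a fixed point with $s\ge1$, let $\mu(D)$ be the maximum of $p$ over the disc $\{x=1,\ |y|\le H\}$.

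\begin{lemma}\label{shape}
There are $\mu_0,r_0>0$ such that the following holds for all large $N$ and all fixed points with $s\in[2,3]$. We have $p<0$ on $\partial\T$. The set $D$ is detached, a necklace, or a ring according to whether $\mu(D)$ is negative, zero, or positive. If $|\mu(D)|<\mu_0$, then the maximum is attained at a critical point $X_*$ of $p$, and \eqref{expansion} holds for $|X|<r_0$ with uniform constants.
\end{lemma}
\begin{proof}
Arguing by contradiction, it suffices to take a sequence as in \eqref{compact} and to prove the claims for large $k$, with constants which may depend on the limit. The last claim needs to be checked only when $\mu(D^k)\to0$. Since $u<0$ on $\partial\T$, the same is true for $p_k$.

Let $O$ be the point $x=1$, $y=0$. Then $\mu(D^k)\to u(O)$. We know that $u_r<0$ off the axis and that $u>0$ at the center of the cell. Moreover, $u_x<0$ for $0<x<1$ unless the limit is a cylinder. So, modulo the period, $O$ is the only point where $u$ and $\nabla u$ can vanish together.

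If $u(O)\ne0$, then zero is a regular value of $u$, and $D^k$ is a $C^1$-small deformation of the limit. The limit is a tube when $u(O)>0$ and a chain of disjoint star-shaped bodies when $u(O)<0$. So $D^k$ is a ring or is detached, respectively.

Let $u(O)=0$. A point $X_k$ where $\mu(D^k)$ is attained tends to $O$. It lies in the plane $z=0$ by Lemma \ref{mono}, and it is critical because $p_k$ is even with respect to the plane $x=1$. In the Cartesian coordinates centered at $X_k$, the function $p_k$ satisfies \eqref{local} with a fixed $C_0$ and with $\omega_k=\beta_k/R_k\to0$. By Lemma \ref{start}, we can fix $t_0$ at which the function $\tau$ of $u$ exceeds $2\tau_0$. One integration by parts shows that $M(t_0)$ is continuous under $C^1$ convergence. Hence Lemma \ref{ode} applies to $p_k$ for large $k$. It gives \eqref{expansion} and \eqref{saddle} in the ball of radius $e^{-t_0}$ about $X_k$.

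Outside this ball and its rotated copies, \eqref{compact} shows that $\nabla p_k\ne0$ on $\partial D^k$ and that $p_k<0$ on the disc $x=1$. Together with \eqref{saddle}, this has two consequences. First, $\partial D^k$ is analytic, except at the copies of $X_k$ when $\mu(D^k)=0$. Second, the set
\[
W_1=\{|y|\le H:\ p_k|_{x=1}\ge0\}
\]
is empty, the single point $X_k$, or a closed star-shaped disc, according to whether $\mu(D^k)$ is negative, zero, or positive.

By \eqref{compact}, the set $W_0=\{|y|\le H:\ p_k|_{x=0}\ge0\}$ is a closed disc with $C^1$ boundary. The limit depends on $x$, so $\partial_xp_k<0$ for $0<x<1$ by Lemma \ref{mono}. Hence the closure of the cell is
\[
\{y\in W_0,\ |x|\le h_k(y)\}.
\]
Here $h_k\le1$ is continuous, positive inside $W_0$, zero on $\partial W_0$, and equal to $1$ exactly on $W_1$. This set is a topological ball, and consecutive cells meet along copies of $W_1$. The three possibilities for $W_1$ give the three kinds of figures.
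\end{proof}

\section{The proof of the main theorems.}

Let $\mathcal F\subset[0,3]\times\K$ be the compact set of all fixed points. By Lemma \ref{map}, the weak-$*$ and $L^1$ topologies agree on $\mathcal F$, and $p$ depends continuously on the point of $\mathcal F$ when $s>0$. Let $\mathcal G$ be the closed subset obtained by discarding the fixed points with $1<s<2$ for which $D\not\subset B(m_0)$. A fixed point with $1\le s\le2$ and $D\subset B(m_0)$ satisfies \eqref{fixed} with $Q=B(m_0)$. So it is also a fixed point for $s=1$, with the same $p$. Thus (a) or (c) applies to every point of $\mathcal G$ with $s>0$.

\begin{lemma}\label{positive}
For large $N$, every point of $\mathcal G$ with $s>0$ has $\omega>0$, and hence is a figure of equilibrium.
\end{lemma}
\begin{proof}
By (a) and (c), $p=0$ on $\partial D$. Suppose first that $D$ is detached. Then $\int_{D_0}\nabla p\,dX=0$, and the self-attraction of $D_0$ has zero resultant. So the centrifugal force on $D_0$ balances the attraction of the other bodies. The $j$-th of them, $1\le j<N$, is the mirror image of $D_0$ in the plane containing $\{\theta=\pi j/N\}$, and $D_0$ lies on one side of that plane. By symmetry and Newton's third law, its pull on $D_0$ is normal to the plane. It is therefore a positive multiple of $(-\sin\frac{\pi j}N,\cos\frac{\pi j}N,0)$. Taking first components, we get $\omega\int_{D_0}\rho\cos\theta\,dX>0$, so $\omega>0$.

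In the remaining cases $m\ge m_0$. The field $\nabla\log\rho$ is divergence free in $\T$, so $\int_D\nabla p\cdot\nabla\log\rho\,dX=0$. Symmetrizing the gravitational term, we obtain
\[
8\pi\omega|D|=\iint_{D\times D}\Bigl(2-2\cos(\theta-\theta')-\frac{(\rho-\rho')^2}{\rho\rho'}\cos(\theta-\theta')\Bigr)\frac{dX\,dX'}{|X-X'|^3}.
\]
Fix $X$. Since $|\rho-\rho'|\le\min(2H,|X-X'|)$, the integral in $X'$ of the last term is $O(N^{-2})$. The term $2-2\cos(\theta-\theta')$ is nonnegative, and the $j$-th cell from $X$ contributes at least $cm/(jN^2)$ to its integral for $2\le j\le N/4$. Hence $\omega N^2\ge cm_0\log N-C>0$ for large $N$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{neck}]
Let $\mathcal A\subset\mathcal G$ be the closed set of axisymmetric fixed points with $s\in[2,3]$. We claim that $\mathcal U=\mathcal G\setminus\mathcal A$ is open in $\mathcal F$. Only the points with $1\le s\le2$ need attention. Such a point of $\mathcal U$ has $D\subset B(m_0)$, either by definition or by (b). By (a), $p<0$ on the compact set $\overline\T\setminus B(m_0)$. This inequality persists for the nearby fixed points, so they belong to $\mathcal U$.

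By the continuation theorem, $\mathcal F$ contains a continuum $\mathcal B$ which meets $s=0$ and $s=3$. The only fixed point at $s=0$ is $o=(0,0)\in\mathcal U$. By (b), all fixed points at $s=3$ are in $\mathcal A$. Let $\mathcal B'$ be the closure of the component of $o$ in $\mathcal B\cap\mathcal U$. It is a continuum in $\mathcal G$, and by boundary bumping it contains a point $\alpha\in\mathcal A$. Let $\mathcal B''$ be the component of $\alpha$ in $\mathcal B'\setminus\{o\}$. By boundary bumping again, $o$ lies in its closure.

We define $\mathcal C_N$ as the family of the sets $D$ which occur in $\mathcal B''$. It is connected, and it consists of figures of equilibrium by Lemma \ref{positive}. Property (1) follows from (a) and (c). Property (2) follows from Lemma \ref{small}, because $o\in\overline{\mathcal B''}$. The point $\alpha$ is a limit of points of $\mathcal U$. Those close to $\alpha$ do not lie in $B(m_0)$, so they have $s\ge2$ and are not axisymmetric. Choosing one of them sufficiently close to $\alpha$ for each $N$ and applying Lemma \ref{rigid}, we get (3).

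It remains to follow the neck. At $\alpha$, the value $\mu(D)$ tends as $N\to\infty$ to $k_*^2/(4\pi^2)$, the pressure on the axis of the limiting cylinder. At the points of $\mathcal G$ with $1\le s<2$, we have $\mu(D)\le-c$ by (a). Decrease $\mu_0$ so that the former value exceeds $\mu_0$ and the latter values are below $-\mu_0$. Consider the function on $\mathcal B''$ which equals $\max(\mu(D),-\mu_0)$ for $s\ge1$ and $-\mu_0$ for $s\le1$. It is continuous, and $\mathcal B''$ is connected. So it takes every value in $(-\mu_0,\mu_0)$, necessarily at points with $s\ge2$. Lemma \ref{shape} now gives Theorem \ref{neck}, and the value $\mu=0$ gives (4).
\end{proof}

\section{Appendix.}

The first lemma is a smooth version of the projection estimates in \cite{asw}. Let $\zeta$ be the radial function, supported in the unit ball, for which $\nabla\zeta=-X\varphi$.

\begin{lemma}\label{taylor}
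If $v$ satisfies \eqref{local} and $t\ge3$, then for $|X|\le e^{-t}$,
\[
|\nabla v(X)-M(t)X|\le Ce^{-t},\qquad\bigl|v(X)-\mu-\tfrac12X\cdot M(t)X\bigr|\le Ce^{-2t}.
\]
Moreover,
\begin{equation}\label{flow}
\dot M(t)=\int\chi_{\{v>0\}}(e^{-t}X)\,D^2\zeta(X)\,dX.
\end{equation}
In particular, $|\dot M|\le C$ and $|M(t)|\le Ct$. The constants depend only on $C_0$.
\end{lemma}
\begin{proof}
Since $v$ and $\Delta v$ are bounded, the Calder\'on--Zygmund estimates bound $D^2v$ in $BMO$ on the ball $|X|<1/4$. By the John--Nirenberg inequality, the mean of $|D^2v-M(t)|^4$ over the ball $|X|\le e^{-t}$ is bounded. Morrey's inequality and $\nabla v(0)=0$ give the first estimate, and integration gives the second.

Put $V(X)=(D^2v)(e^{-t}X)$. In the sense of distributions,
\[
\dot M=-\int(X\cdot\nabla V)\,\varphi=\int\nabla V\cdot\nabla\zeta=-\int V\,\Delta\zeta=-\int(\Delta v)(e^{-t}X)\,D^2\zeta.
\]
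Since $\int D^2\zeta=0$, this is \eqref{flow}.
\end{proof}

\begin{lemma}\label{cone}
Let $|\delta|\le1/2$. The set $\{|X|\le1,\ |P_\delta|\le\varepsilon\}$ has volume at most $C\varepsilon$. The matrix $F=\int_{\{P_\delta>0\}}D^2\zeta\,dX$ is diagonal and trace-free, and
\[
F_{11}=2\gamma+O(\delta^2),\qquad F_{33}-F_{22}=\gamma\delta+O(\delta^2).
\]
\end{lemma}
\begin{proof}
Zero is a regular value of $P_\delta$ on the unit sphere. So the set $\{|P_\delta|\le\varepsilon\}$ occupies a fraction at most $C\varepsilon/r^2$ of the sphere $|X|=r$. Integration in $r$ gives the volume bound.

Integrating $D^2\zeta$ along rays and using $\zeta'(r)=-r\varphi(r)$, we find
\[
F=\frac1{4\pi}\int_{S^2\cap\{P_\delta>0\}}(3X\otimes X-I)\,dS.
\]
Write $\eta=\sqrt{1-\xi^2}\,(\cos\phi,\sin\phi)$ on the sphere. The domain of integration is $|\xi|>w(\phi)$, where
\[
w=\Bigl(\frac{1+\delta\cos2\phi}{3+\delta\cos2\phi}\Bigr)^{1/2}=\frac1{\sqrt3}+\gamma\delta\cos2\phi+O(\delta^2).
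\]
Therefore
\[
F_{11}=\frac1{2\pi}\int_0^{2\pi}(w-w^3)\,d\phi=2\gamma+O(\delta^2)
\]
and
\[
F_{33}-F_{22}=-\frac3{2\pi}\int_0^{2\pi}\cos2\phi\int_w^1(1-\xi^2)\,d\xi\,d\phi=\gamma\delta+O(\delta^2).\qedhere
\]
\end{proof}

\end{document}
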